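\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[Hulls of closed surfaces]{Polynomial hulls of closed surfaces in $\C^2$ contain analytic discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that the polynomial hull of every closed $C^2$-smooth surface in $\C^2$ contains a hypersurface foliated by analytic discs. Finitely many singular points of arbitrary type are allowed, so the result applies to all Lagrangian inclusions.
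\end{abstract}

\maketitle

\section{Introduction}

This paper establishes the existence of analytic structure in the polynomial hull of an arbitrary closed real surface in $\C^2$. The polynomial hull of a compact set $K\subset\C^2$ is
\[
\wh K=\{\xi\in\C^2 : |P(\xi)|\le \|P\|_K \text{ for all holomorphic polynomials } P\}.
\]
By a \emph{closed surface with finitely many singularities} we mean a set $S=F(S_0)$, where $S_0$ is a compact connected surface without boundary, orientable or not, and $F:S_0\to\C^2$ is a continuous map which is an injective $C^2$-smooth immersion outside a finite, possibly empty, set. Nothing is assumed about the singular points or the complex tangencies of $S$.

An \emph{analytic disc} is the image of a nonconstant holomorphic map $f:G\to\C^2$ of a Jordan domain. It is \emph{attached to $S$ along an arc} if $f$ extends continuously to an open arc of $\partial G$ and maps this arc into $S$. A \emph{Levi-flat hypersurface} will mean a topologically embedded open $3$-cell foliated by analytic discs. We prove the following.

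\begin{theorem}\label{t.main}
Let $S\subset\C^2$ be a closed surface with finitely many singularities. Then $\wh S\setminus S$ contains a Levi-flat hypersurface. Its leaves are attached to $S$ along Lipschitz arcs, and these arcs cover a nonempty open subset of $S$.
\end{theorem}

A closed surface in $\C^2$ is never polynomially convex, for topological reasons (Browder \cite{Br}, Duchamp and Stout \cite{DS}), but a nontrivial hull need not contain an analytic disc (Stolzenberg \cite{St}). Discs have been found under various additional hypotheses. Bishop \cite{Bi} constructed them near an elliptic complex point. Generic spheres in strictly pseudoconvex boundaries were filled with discs by Bedford and Gaveau \cite{BG}, Bedford and Klingenberg \cite{BK} and Kruzhilin \cite{K}, and Shcherbina \cite{Sh} treated spheres which are continuous graphs over strictly convex surfaces in $\C\times\R$. Gromov \cite{Gr} found discs for Lagrangian surfaces, Alexander \cite{A2} for totally real ones, and Shafikov and Sukhov \cite{SS2} extended this method to immersions; see also Duval and Gayet \cite{DG}. None of these results covers a surface of genus at least two all of whose complex points are hyperbolic, and such surfaces exist in every such genus \cite{F1}. As far as we know, the existence of even one analytic disc in the hull was open in general, also for real analytic surfaces. The dimension of the ambient space matters: every closed surface has a smooth embedding into $\C^3$ whose hull is nontrivial and contains no analytic disc \cite{ISW,IS}.

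The method has two further consequences. A \emph{Lagrangian inclusion}, in the sense of Givental \cite{Gi}, is a closed surface in $\C^2$ which is embedded and Lagrangian apart from finitely many double points and open Whitney umbrellas. The first corollary is a special case of Theorem~\ref{t.main}.

\begin{cor}\label{c.lagr}
The polynomial hull of every Lagrangian inclusion $S\subset\C^2$ contains a one-parameter family of disjoint analytic discs, each attached to $S$ along an arc.
\end{cor}

\begin{cor}\label{c.suban}
If $K\subset\C^2$ is a compact subanalytic set with $H^2(K;\Z)\ne0$, then $\wh K$ contains an analytic disc.
\end{cor}

Some regularity is needed in these statements, since topology alone does not produce discs.

\begin{theorem}\label{t.example}
The unit sphere in $\C^2$ contains a compact set $K$ with $\check H^2(K;\Z)\neq0$ such that $\wh K$ contains no analytic disc.
\end{theorem}

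To prove Theorem~\ref{t.main} we cut off a small convex cap of $S$ by a real hypersurface foliated by complex curves, each of which meets $S$ in at most two points. Because $S$ is closed, the two points lie in one component of the intersection of the curve with $\wh S$. This makes the boundary of the cap contractible in every neighbourhood of the cross-section of the hull, and Dehn's lemma closes up the cap to an embedded sphere arbitrarily near $\wh S$. Such a sphere can be filled with analytic discs by the theorem of Bedford, Klingenberg and Kruzhilin. We have no control of the shape of its new half. However, the cap is two-sheeted over a coordinate plane, and this forces the discs to be graphs over domains of a fixed size, so that they converge to discs in $\wh S$. Passing to a limit of fillings whose leaves are graphs is an idea of Shcherbina \cite{Sh}, and the link between connected fibres and analytic graphs in hulls goes back to S\l odkowski \cite{Sl}.

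The motivation for this work comes from the study of open Whitney umbrellas by Shafikov and Sukhov \cite{SS1,SS2} and by Mitrea and Shafikov \cite{MS}, which was aimed at the global geometry of Lagrangian inclusions. By \cite{MS}, a Lagrangian inclusion is locally polynomially convex at every point, so its singularities generate no small discs. Gromov's theorem does not extend to this setting either: there are exact Lagrangian surfaces with umbrellas \cite{NS}, and by Stokes' theorem no disc has a smooth boundary in the regular part of such a surface. Even a totally real torus may fail to contain the whole boundary of any analytic disc \cite{A3}. Attachment along an arc is a form of the theorems of Bishop and Gromov that holds for all closed surfaces. We do not know whether Theorem~\ref{t.main} is true for topological surfaces, or for closed $n$-manifolds in $\C^n$ with $n\ge3$.

\section{Reduction to a Local Problem}\label{s.local}

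In this section we state a local theorem, deduce Theorem~\ref{t.main} and Corollary~\ref{c.suban} from it, and choose coordinates for its proof. Throughout, $K\subset\C^2$ is compact, $X=\wh K$, and $M$ is a relatively open subset of $K$ which is an embedded surface of class $C^2$.

\subsection{Essential and exposed points}
If $\sigma\subset M$ is an open $2$-cell containing a point $p$, then $\check H^2(K,K\setminus\sigma;\Z)\cong\Z$. The image of a generator in $\check H^2(K;\Z)$ is denoted by $[p]$. Up to sign, it is independent of $\sigma$ and locally constant in $p$. We call $p$ \emph{essential} if $[p]\neq0$.

We call $p\in M$ \emph{exposed} if there are a polynomial $\zeta$ and a constant $\kappa>0$ such that
\begin{equation}\label{e.exposed}
\zeta(p)=0,\qquad \im\zeta(\xi)\ge\kappa|\xi-p|^2\quad\text{for all }\xi\in K.
\end{equation}
Let $\Gamma$ be the Shilov boundary of $K$, that is, the smallest closed subset of $K$ with hull $X$.

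\begin{lemma}\label{l.exposed}
The exposed points at which $M$ is totally real form an open subset of $M$ which is dense in $\Gamma\cap M$.
\end{lemma}

\begin{proof}
An exposed point belongs to $\Gamma$, since $e^{i\zeta}$ peaks there. Let $O\subset M$ be an open set meeting $\Gamma$. There is a polynomial $h$ with $\|h\|_{K\setminus O}<\|h\|_K$. Put $H(\xi)=(h(\xi),\delta\xi)\in\C^3$. For small $\delta>0$ the maximum of $|H|$ on $K$ is attained at a point $p\in O$, and on $K$ we have
\[
\delta^2|\xi-p|^2\le|H(\xi)-H(p)|^2\le 2|H(p)|^2-2\re\langle H(\xi),H(p)\rangle .
\]
The right-hand side is the imaginary part of a polynomial vanishing at $p$. Thus $p$ is exposed.

Suppose that \eqref{e.exposed} holds. In a chart of $M$, the Hessian of $\im\zeta|_M$ is positive definite near $p$. For $p'\in M$ close to $p$, add to $\zeta$ a small complex affine function so that the sum vanishes at $p'$ and its imaginary part, restricted to $M$, is critical at $p'$. The Hessian remains uniformly positive definite on a fixed ball of the chart, and the imaginary part remains positive on the rest of $K$. Hence $p'$ is exposed.

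Finally, an open set of exposed points cannot consist of complex points. It would then be a complex curve, on which the harmonic function $\im\zeta$ has a strict minimum.
\end{proof}

\begin{theorem}\label{t.local}
Let $p\in M$ be essential, exposed and totally real. Then $X\setminus K$ contains a Levi-flat hypersurface whose leaves are attached to $M$ along Lipschitz arcs. These arcs cover a neighbourhood of $p$ in $M$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $E\subset S$ be the image of the exceptional finite set. Put $K=S$ and $M=S\setminus E$. The map $F:F^{-1}(M)\to M$ is a proper injective immersion, so $M$ is an embedded surface. For $p\in M$ the class $F^*[p]$ generates $H^2(S_0;\Z)$, which is $\Z$ or $\Z/2$. Thus all points of $M$ are essential. Finite sets are polynomially convex, so $\Gamma\not\subset E$. Now apply Lemma~\ref{l.exposed} and Theorem~\ref{t.local}.
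\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.suban}]
Choose a subanalytic triangulation of $K$ whose open simplices are analytic submanifolds \cite{H}. Its $2$-skeleton has $H^2\ne0$. We may replace $K$ with a minimal subcomplex of the $2$-skeleton having this property. Then $K$ is connected, and $H^2(K\setminus\sigma;\Z)=0$ for each open $2$-simplex $\sigma$. Let $M$ be the union of these simplices. By the exact sequence of the pair $(K,K\setminus\sigma)$, all points of $M$ are essential. If $\Gamma$ meets $M$, we conclude as above.

Otherwise $X=\wh E$, where $E$ is the $1$-skeleton. The set $E$ is connected and has finite length. By a theorem of Alexander \cite{A1}, $\wh E\setminus E$ is then empty or a one-dimensional analytic subset of $\C^2\setminus E$. It is not empty, because it contains $M$.
\end{proof}

\subsection{The hull near an exposed point}
From now until the end of Section~\ref{s.final}, the point $p$ is as in Theorem~\ref{t.local}. After an affine change of variables, $p=0$ and $T_0M=\R^2$. The imaginary part of a complex linear form with real coefficients is then $O(|\xi|^2)$ on $K$.

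By \eqref{e.exposed}, the form $d\zeta(0)$ has real coefficients. Adding to $\zeta$ a small form of this kind, we may assume that $d\zeta(0)\ne0$. Put $z=\zeta$, and let $w$ be a linear form with real coefficients, independent of $d\zeta(0)$. We write $z=x+iy$ and $w=u+iv$, and take $w$ so small that $|v|\le y/2$ on $K$.

The polynomials $z,w$ map a neighbourhood of $p$ biholomorphically onto a ball of radius less than $1/2$ centred at the origin. We identify the neighbourhood with this ball. Near the origin, $K$ is a graph
\begin{equation}\label{e.graph}
y=\phi(x,u),\qquad v=\psi(x,u),
\end{equation}
where $\phi$ and $\psi$ are $C^2$-smooth and vanish at $0$ together with their gradients. Since $y\pm v\ge\kappa|\xi|^2/2$ on $K$, the functions $\phi\pm\psi$ have positive definite Hessians at $0$. Fix a closed disc $B\subset\R^2_{(x,u)}$ centred at $0$ on which
\begin{equation}\label{e.convex}
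\operatorname{Hess}(\phi\pm\psi)>0,\qquad |\nabla\phi|<\tfrac1{10},\qquad|\nabla\psi|<\tfrac1{10}.
\end{equation}
In particular, $\phi$ is strictly convex on $B$. For a point $q$ of the graph set
\[
\ell_q^\pm=y\pm v-T_q(\phi\pm\psi)(x,u),
\]
where $T_q$ denotes the first order Taylor polynomial at $(x(q),u(q))$. These functions are defined on all of $\C^2$, and they are imaginary parts of polynomials.

\begin{lemma}\label{l.support}
For sufficiently small $r>0$ the following hold.
\begin{enumerate}[(i)]
\item The set $\{\phi\le5r\}$ lies in the interior of $B$, and $K\cap\{y\le5r\}$ is the part of the graph \eqref{e.graph} over it. All points of this cap are essential.
\item If $q\in K\cap\{y\le 5r\}$, then $\ell^\pm_q>0$ on $X\setminus\{q\}$. In particular, no analytic disc in $X$ passes through $q$.
\item The set $X\cap\{y\le5r\}$ lies in the coordinate ball and is contained in the convex body
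\[
Q=\{(x,u)\in B,\ \ \phi(x,u)\le y\le5r,\ \ |v|\le1\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{e.exposed}. By \eqref{e.convex}, $\ell_q^\pm$ is positive on the graph over $B$ except at $q$, where it vanishes. If $q$ is close to $p$, it is also positive on the rest of $K$, because $\ell^\pm_p=y\pm v$ has a positive lower bound there. Write $\ell_q^\pm=\im h$, and let $\xi\in X$ satisfy $\ell_q^\pm(\xi)\le0$. For every polynomial $P$,
\[
|P(\xi)|\le\|Pe^{ikh}\|_K\longrightarrow|P(q)|\qquad (k\to\infty).
\]
Hence $\xi=q$. The last assertion of (ii) follows from the minimum principle.

Taking $q=p$ we see that $y>0$ on $X\setminus\{p\}$, so $X\cap\{y\le5r\}$ shrinks to $p$ as $r\to0$. For a point $\xi$ of this set let $q$ be the point of the graph with the same coordinates $(x,u)$. Then $2(y-\phi(x,u))=\ell_q^+(\xi)+\ell_q^-(\xi)\ge0$, which gives (iii).
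\end{proof}

We fix such an $r$ and put
\[
Z=\bigl(K\cap\{y\le5r\}\bigr)\cup\bigl(X\cap\{y=5r\}\bigr).
\]
By the lemma, $Z\subset X\cap\partial Q$.

\section{The Cross-Section of the Hull}\label{s.section}

Here we show that the cross-section $X\cap\{y=5r\}$ spans the boundary of the cap in a homotopical sense. Let $I$ be the projection of the convex set $\{\phi\le5r\}$ to the $x$-axis. For $x\in I$ put
\[
X_x=\{w\in\C : (x+5ir,w)\in X\}.
\]
This is a compact plane set, and its complement is connected by the maximum principle. The line $\{z=x+5ir\}$ meets $K$ in two points $p_\pm(x)=(x+5ir,w_\pm(x))$. They depend continuously on $x$ and coincide exactly at the endpoints of $I$. When they are distinct, $\partial\phi/\partial u\neq0$ at both of them, so $z|_M$ is a local homeomorphism there.

\begin{lemma}\label{l.connected}
The points $w_+(x)$ and $w_-(x)$ belong to the same connected component $Y_x$ of $X_x$.
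\end{lemma}

\begin{proof}
Suppose not, and let $c=x+5ir$. Then $X\cap\{z=c\}$ is the union of two disjoint compact sets $A_\pm$ with $p_\pm(x)\in A_\pm$. Let $\chi\ge0$ be a continuous function on $X$ which equals $1$ near $A_+$ and vanishes near $A_-$. The functions $z-c$ and $\chi$ have no common zero on $X$, so
\[
g=(z-c)/\chi
\]
is a continuous map from $X$ to the Riemann sphere $\mathbb P^1$. The only zero of $g|_K$ is $p_+(x)$, and $g|_K$ is a local homeomorphism there. Hence the pullback under $g|_K$ of a generator of $H^2(\mathbb P^1;\Z)$ is $\pm[p_+(x)]\neq0$.

On the other hand, this pullback factors through $\check H^2(X;\Z)$. This group vanishes for every polynomially convex compact set in $\C^2$; see \cite{AN,F2}. We have a contradiction.
\end{proof}

\begin{lemma}\label{l.loop}
The circle $\gamma=K\cap\{y=4r\}$ is null-homotopic in every neighbourhood $N$ of $Z\cap\{y\ge4r\}$.
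\end{lemma}

\begin{proof}
Within $K\cap\{4r\le y\le5r\}$ the circle $\gamma$ is homotopic to $K\cap\{y=5r\}$, which is the union of the two arcs $p_\pm(I)$. We contract the latter circle in $N\cap\{y=5r\}$, viewed as an open subset of $\R_x\times\C_w$.

Let $x_0\in I$. As $X_{x_0}$ does not separate the plane, it has arbitrarily small neighbourhoods all of whose components are simply connected. Since $X$ is compact, such a neighbourhood contains $X_x$ for $x$ near $x_0$. Its component containing $w_+(x_0)$ also contains $w_+(x)$ for $x$ near $x_0$, and therefore contains $Y_x$. By compactness, we can divide $I$ into consecutive closed intervals $I_1,\dots,I_m$ and find simply connected domains $V_j\subset\C$ such that
\[
I_j\times V_j\subset N,\qquad Y_x\subset V_j\quad\text{for }x\in I_j.
\]
Over the common endpoint $x_j$ of $I_j$ and $I_{j+1}$, join $w_-(x_j)$ to $w_+(x_j)$ by a path in $V_j\cap V_{j+1}$. This is possible by Lemma~\ref{l.connected}. The paths cut the circle into $m$ loops, and the $j$-th loop lies in the simply connected set $I_j\times V_j$.
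\end{proof}

\section{Reduction to Spheres}\label{s.spheres}

We call a smoothly embedded $2$-sphere $\Sigma\subset\C^2$ \emph{filled} if it is given with a family of $C^1$-smooth embeddings of the closed unit disc into $\C^2$, holomorphic in the interior, whose images are pairwise disjoint and whose boundaries lie in $\Sigma$ and have dense union in $\Sigma$. We use the following theorem of Bedford and Klingenberg \cite{BK} and Kruzhilin \cite{K}; see also Eliashberg \cite{E}.

\smallskip
\emph{A smooth $2$-sphere embedded in the boundary of a smoothly bounded strongly convex domain in $\C^2$ can be filled after an arbitrarily $C^2$-small perturbation.}
\smallskip

In the full statement the perturbed sphere bounds a $3$-ball foliated by analytic discs. We have discarded the finitely many leaves that meet complex points of the sphere.

Let $B'=\{\phi\le2r\}\subset B$. This is a compact convex set.

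\begin{prop}\label{p.spheres}
There is a sequence of filled spheres $\Sigma_n$ with the following properties.
\begin{enumerate}[(i)]
\item Every neighbourhood of $Z$ contains $\Sigma_n$ for all large $n$.
\item $\Sigma_n$ contains a graph $M_n=\{y=\phi_n(x,u),\ v=\psi_n(x,u)\}$ over $B'$, where $\phi_n\to\phi$ and $\psi_n\to\psi$ in $C^2(B')$.
\item On $\Sigma_n\setminus M_n$ we have $y>3r/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $C^\infty$-smooth functions $\alpha_k\to\phi$ and $\beta_k\to\psi$ in $C^2(B)$, and put
\[
\Omega_k=\bigl\{(x,u)\in B,\ \ e^{k(\alpha_k(x,u)-y)}+e^{k(y-5r)}+e^{k(v^2-1)}<1\bigr\}.
\]
For large $k$ the defining function has positive definite Hessian, and $\alpha_k>5r$ on $\partial B$. Thus $\Omega_k$ is a bounded strongly convex domain with smooth boundary, and $\overline\Omega_k\to Q$ in the Hausdorff metric.

In the region $\{y\le9r/2,\ |v|\le3/4\}$ the boundary $\partial\Omega_k$ has the equation
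\[
y=\alpha_k(x,u)-\tfrac1k\log\bigl(1-e^{k(y-5r)}-e^{k(v^2-1)}\bigr),
\]
and the last term tends to zero in $C^2$. It follows that the smooth disc
\[
\Delta_k=\partial\Omega_k\cap\{v=\beta_k(x,u),\ y\le4r\}
\]
is a graph over a region of the $(x,u)$-plane, and that these graphs converge in $C^2$ to $K\cap\{y\le4r\}$. In particular, $\partial\Delta_k\to\gamma$.

Fix $\e>0$, and let $Z^\e$ be the open $\e$-neighbourhood of $Z$. Let $R_k$ be the radial projection onto $\partial\Omega_k$ from a fixed interior point of $Q$. Since $Z\subset\partial Q$, there is a neighbourhood $N$ of $Z\cap\{y\ge4r\}$ such that $R_k(N)\subset Z^\e\cap\{y>3r\}$ for all large $k$. By Lemma~\ref{l.loop}, the circle $\partial\Delta_k$ is null-homotopic in $N$ for large $k$. It is fixed pointwise by $R_k$, so it is null-homotopic in the $3$-manifold with boundary
\[
V=\partial\Omega_k\cap Z^\e\cap\{y\ge3r\}.
\]
The simple closed curve $\Delta_k\cap\{y=3r\}\subset\partial V$ is homotopic to $\partial\Delta_k$ in $V$. By Dehn's lemma \cite{P}, it bounds a smooth properly embedded disc in $V$.

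We glue this disc to $\Delta_k\cap\{y\le3r\}$ and round the corner. The result is a smooth embedded sphere in $\partial\Omega_k\cap Z^\e$, which can be filled after a $C^2$-small perturbation. Letting $\e\to0$ and $k\to\infty$, and taking the perturbations small enough, we obtain the required sequence.
\end{proof}

For large $n$ the discs filling $\Sigma_n$ lie in the coordinate ball, since they lie in the convex hull of $\Sigma_n$. By (i) and the maximum principle,
\begin{equation}\label{e.limit}
\text{every limit, as $n\to\infty$, of points of these discs belongs to } X.
\end{equation}

\section{Final Step: the Limit of the Discs}\label{s.final}

We first show that the boundaries of the discs cross the cap in a definite direction. In what follows $n$ is large. In particular, $\phi_n$ and $\psi_n$ satisfy \eqref{e.convex} on $B'$, and $\phi_n>r$ on $\partial B'$.

\begin{lemma}\label{l.direction}
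Let $D$ be a disc of the filling of $\Sigma_n$. At each point $q\in\partial D$ with $y(q)\le r$, the positive tangent vector $\tau=(\dot x+i\dot y,\dot u+i\dot v)$ of $\partial D$ satisfies $\dot x>0$ and $|\dot u|\le2\dot x$.
\end{lemma}

\begin{proof}
Consider the affine functions $\ell^\pm=y\pm v-T_q(\phi_n\pm\psi_n)$. They vanish at $q$ and are nonnegative on $M_n$ by convexity. The sets $\Sigma_n\setminus M_n$ accumulate only on the compact set $Z\cap\{y\ge3r/2\}$. On that set the functions $\ell^\pm_{q'}$, with $q'\in K\cap\{y\le r\}$, have a common positive lower bound by Lemma~\ref{l.support}(ii). Therefore $\ell^\pm\ge0$ on $\Sigma_n$ as soon as $n$ exceeds a number independent of $q$ and $D$. By the minimum principle, $\ell^\pm\ge0$ on $D$.

The vector $i\tau$ points into $D$, and so
\[
0\le d\ell^\pm(i\tau)=\dot x\pm\dot u+\nabla(\phi_n\pm\psi_n)\cdot(\dot y,\dot v).
\]
Put $m=|\dot x|+|\dot u|$. Since $\tau$ is a nonzero tangent vector of $M_n$, we have $m>0$ and $|\dot y|,|\dot v|\le m/10$. The last term of the formula is thus at most $0.03\,m$ in absolute value, which gives $\dot x\ge|\dot u|-0.03\,m$. Both assertions follow.
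\end{proof}

Fix $0<a<r/2$ so small that the rectangle $\{|x|\le a,\ |u|\le10a\}$ lies in $\{\phi<r/2\}$. Let $\mathcal A$ be the set of $2$-Lipschitz functions $\theta:[-a,a]\to[-10a,10a]$. It is compact in the uniform metric. For $\theta\in\mathcal A$ put
\begin{gather*}
z_\theta(x)=x+i\phi(x,\theta(x)),\qquad w_\theta(x)=\theta(x)+i\psi(x,\theta(x)),\\
G_\theta=\{x+iy : |x|<a,\ \phi(x,\theta(x))<y<r\}.
\end{gather*}
Define $z^n_\theta$, $w^n_\theta$ and $G^n_\theta$ in the same way, using $\phi_n$ and $\psi_n$.

Let $\mathcal F_n$ be the set of those $\theta\in\mathcal A$ for which the arc $(z_\theta^n,w_\theta^n)$ is a part of the boundary of a disc of the filling of $\Sigma_n$. By Lemma~\ref{l.direction}, a boundary that passes through a point of $M_n$ with $|x|\le a$ and $|u|\le6a$ contains such an arc through that point.

\begin{lemma}\label{l.graph}
Let $\theta\in\mathcal F_n$, and let $D$ be the corresponding disc. Then no other element of $\mathcal F_n$ corresponds to $D$, and $D$ contains the graph $w=g^n_\theta(z)$ of a holomorphic function on $G^n_\theta$. Moreover,
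\begin{equation}\label{e.holder}
|g^n_\theta(c)-w^n_\theta(x)|\le C\left(\frac{|c-z_\theta^n(x)|}{a-|x|}\right)^{1/2},\qquad c\in G^n_\theta,\quad|x|<a,
\end{equation}
where $C$ does not depend on $n$ or $\theta$.
\end{lemma}

\begin{proof}
For $c\notin z(\partial D)$ with $\im c<r$, let $\nu(c)\ge0$ be the number of solutions of $z=c$ in $D$, counted with multiplicity. It equals the winding number of $z(\partial D)$ about $c$. We compute this number in two ways.

First, $\partial D$ is a Jordan curve in the sphere $\Sigma_n$, and so bounds a region $R\subset\Sigma_n$. Up to sign, $\nu(c)$ is the degree of $z|_R$ over $c$. The points of $\Sigma_n$ over $c$ lie in $M_n$ and correspond to the solutions of $\phi_n(\re c,u)=\im c$. Since $\phi_n$ is strictly convex, there are at most two of them. If there are two, the Jacobian $\partial\phi_n/\partial u$ of $z|_{M_n}$ has opposite signs at them. Hence $\nu(c)\le1$ for regular values $c$. As $\nu$ is locally constant, $\nu(c)\le1$ for all $c$.

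Second, we count the crossings of $z(\partial D)$ with the vertical ray going down from $c$. By Lemma~\ref{l.direction} they are all transverse and positive. Thus
\[
\nu(c)=\#\{q\in\partial D : x(q)=\re c,\ y(q)<\im c\}.
\]

Comparing the two counts, we see that $x$ is injective on $\partial D\cap\{y<r\}$. This proves the first assertion. It also follows that $\nu=1$ on $G^n_\theta$, and that $\nu=0$ below the arc $z^n_\theta$. So the part of $D$ over $G^n_\theta$ is the graph of a holomorphic function $g^n_\theta$, and $|g^n_\theta|<1$. No interior point of $D$ lies over a point $z_\theta^n(x)$ with $|x|<a$, because $z$ is an open map on the interior of $D$ and $\nu=0$ below the arc. Therefore $g^n_\theta(c)\to w^n_\theta(x)$ as $c\to z^n_\theta(x)$.

Fix $c_0=z_\theta^n(x)$ with $|x|<a$. The arc $z^n_\theta$ has slope less than $1$, so $|\arg((c-c_0)/i)|\le3\pi/4$ on $G^n_\theta$. There the harmonic function $b(c)=\re\sqrt{(c-c_0)/i}$ satisfies
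\[
\tfrac13|c-c_0|^{1/2}\le b(c)\le|c-c_0|^{1/2}.
\]
On the lower boundary of $G^n_\theta$ we have $|g^n_\theta(c)-w_\theta^n(x)|\le3|c-c_0|$. On the rest of the boundary $|c-c_0|\ge a-|x|$. Hence the bounded subharmonic function $|g^n_\theta-w_\theta^n(x)|$ is at most $C(a-|x|)^{-1/2}b$ on the boundary, and the maximum principle gives \eqref{e.holder}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.local}]
After passing to a subsequence, the closures of the sets $\mathcal F_n$ converge in the Hausdorff metric to a compact set $\mathcal F\subset\mathcal A$.

\smallskip
\emph{The discs.} Let $\theta\in\mathcal F$, and choose $\theta_n\in\mathcal F_n$ with $\theta_n\to\theta$. By Montel's theorem, a subsequence of $g^n_{\theta_n}$ converges locally uniformly on $G_\theta$ to a bounded holomorphic function $g_\theta$. The limit satisfies \eqref{e.holder} with the index $n$ omitted. So it extends continuously to the open arc $z_\theta$, with boundary values $w_\theta$.

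A holomorphic function is determined by its values on a boundary arc. Hence $g_\theta$ depends only on $\theta$, and the whole sequence converges to it. The same argument shows that $g_\theta(c)$ is jointly continuous in $\theta\in\mathcal F$ and $c\in G_\theta$. The graph $D_\theta$ of $g_\theta$ is an analytic disc attached to $M$ along the Lipschitz arc $(z_\theta,w_\theta)$. It lies in $X$ by \eqref{e.limit}, and it does not meet $K$ by Lemma~\ref{l.support}(ii).

\smallskip
\emph{The discs are disjoint.} Let $\theta\ne\theta'$ be elements of $\mathcal F$. For large $n$ their approximations $\theta_n$ and $\theta'_n$ belong to different discs of the filling, so $g^n_{\theta_n}-g^n_{\theta'_n}$ has no zeros. By Hurwitz's theorem, either $D_\theta$ and $D_{\theta'}$ are disjoint, or $g_\theta=g_{\theta'}$ on the connected set $G_\theta\cap G_{\theta'}$.

Suppose the latter, and choose $|x|<a$ with $\theta(x)\ne\theta'(x)$. If $z_\theta(x)=z_{\theta'}(x)$, the two functions have different limits at this point, which is absurd. Otherwise one of the two points, say $z_\theta(x)$, lies above the other. Then $D_{\theta'}$ contains the point $(z_\theta(x),w_\theta(x))\in K$, which is also impossible.

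\smallskip
\emph{The discs form a hypersurface.} Distinct elements of $\mathcal F_n$ have disjoint graphs. So $\mathcal F_n$ is totally ordered by the pointwise order, and the same is true of $\mathcal F$. Since the boundaries of the discs are dense in $\Sigma_n$, every point of the rectangle $\{|x|\le a,\ |u|\le5a\}$ lies on the graph of some $\theta\in\mathcal F$. Choose $\theta_\pm\in\mathcal F$ with $\theta_\pm(0)=\pm3a$. Then $a\le\pm\theta_\pm\le5a$. Let
\[
\mathcal F'=\{\theta\in\mathcal F:\theta_-\le\theta\le\theta_+\}.
\]
The map $\theta\mapsto\int_{-a}^a\theta\,dx$ is an increasing homeomorphism of $\mathcal F'$ onto a compact subset of $\R$. This subset has no gaps. Indeed, given two distinct elements of $\mathcal F'$, take a point strictly between their graphs; an element of $\mathcal F$ through that point lies strictly between them. Thus $\mathcal F'$ is an arc with endpoints $\theta_\pm$.

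It follows that the pairs $(c,\theta)$ with $\theta\in\mathcal F'\setminus\{\theta_\pm\}$ and $c\in G_\theta$ form an open $3$-cell. The map $(c,\theta)\mapsto(c,g_\theta(c))$ takes it continuously and injectively into $X\setminus K$. To check that the inverse is continuous, suppose that $(c_j,g_{\theta_j}(c_j))\to(c,g_\theta(c))$ and $\theta_j\to\theta'\in\mathcal F'$. The point $c$ cannot lie on the arc $z_{\theta'}$, for then the limit would belong to $K$ by \eqref{e.holder}. Hence $c\in G_{\theta'}$ and $g_{\theta'}(c)=g_\theta(c)$, which gives $\theta'=\theta$.

The image is therefore a Levi-flat hypersurface with leaves $D_\theta$. The arcs along which they are attached cover the part of $M$ over $\{|x|<a,\ |u|<a\}$, which is a neighbourhood of $p$.
\end{proof}

\section{A Two-Cycle without Analytic Discs}\label{s.example}

It remains to prove Theorem~\ref{t.example}. In this section $(z,w)$ are the standard coordinates and $\mathbb B$ is the closed unit ball.

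Consider triples $(\lambda,c,\rho)$, where $\lambda$ is one of the functions $z,w$, the point $c$ lies in $\mathbb Q+i\mathbb Q$ with $|c|\le1$, and $\rho>0$ is rational. A \emph{section} for such a triple is a holomorphic map $s:\{|t-c|<\rho\}\to\mathbb B$ with $\lambda(s(t))=t$. Every analytic disc in $\mathbb B$ contains the image of a section for some triple. We enumerate the triples by $k=1,2,\dots$.

We construct polynomials $f_k$ and numbers $\e_k>0$ such that the sets
\[
U_k^\pm=\mathbb B\cap\{\pm\im f_k>\e_k\},\qquad X_k=\mathbb B\cap\{|\im f_k|\le\e_k\}
\]
have two properties: $U_{k-1}^\pm\subset U_k^\pm$, and $X_k$ contains no section for the $k$-th triple. We start with $f_0=w$ and $\e_0=1/2$.

Suppose that $f=f_{k-1}$ and $\e=\e_{k-1}$ are given. Let $(\lambda,c,\rho)$ be the $k$-th triple, and put $m=\|f\|_{\mathbb B}$. By Runge's theorem there is a polynomial $\Phi$ in one variable such that
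\[
|\Phi|>m/\rho\ \text{ on }[-m,m],\qquad|\Phi|<\e/4\ \text{ on }\{|t|\le m,\ |\im t|\ge\e\}.
\]
Put
\[
f_k=f+(\lambda-c)\,\Phi(f).
\]
Then $\pm\im f_k>\e/2$ on $U^\pm_{k-1}$. Suppose that $\im f_k$ vanishes on a section $s$. Then $f_k\circ s$ is a real constant $t_0$, and evaluating at $c$ gives $t_0=f(s(c))\in[-m,m]$. Differentiating at $c$, we obtain
\[
(f\circ s)'(c)+\Phi(t_0)=0 .
\]
This contradicts the Cauchy estimate $|(f\circ s)'(c)|\le m/\rho$. By Montel's theorem, $X_k$ contains no section once $\e_k<\e/2$ is small enough. This finishes the induction.

Each $X_k$ is polynomially convex, and hence so is $X_\infty=\bigcap X_k$. By construction, $X_\infty$ contains no analytic disc. Let $K=X_\infty\cap\partial\mathbb B$. Then $\wh K\subset X_\infty$. The complement of $K$ in the sphere is the union of the two disjoint nonempty open sets $\partial\mathbb B\cap\bigcup_kU_k^\pm$. By Alexander duality,
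\[
\check H^2(K;\Z)\cong\widetilde H_0(\partial\mathbb B\setminus K;\Z)\ne0,
\]
and Theorem~\ref{t.example} is proved.

\end{document}
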